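\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\title{The full range of Sobolev smoothing for averages over real analytic surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every real analytic surface in $\R^3$ we determine, up to endpoints, the pairs $(p,s)$ for which the associated local averaging operator maps $L^p(\R^3)$ to $L^p_s(\R^3)$. No convexity, genericity or condition on the Hessian determinant is required. The region is a convex polygon that can be read off from finitely many Newton polygons. This completes a theorem of Greenblatt, which is sharp under an inequality between the sublevel exponents of the graphing function and of its Hessian determinant. The main new estimate is an $L^4$ bound for thin curved strips of the surface, obtained from the wave envelope inequality of Guth, Wang and Zhang. We also deduce an $L^p$ to $L^q$ theorem, which is sharp up to endpoints whenever the sublevel exponent is given by the Newton distance in some linear coordinates.
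\end{abstract}

\section{Introduction and theorem statements}

Convolution with a smooth measure on a surface of nonzero curvature in $\R^3$ gains $2/p$ derivatives on $L^p$ for $p\ge2$. In this paper we find the gain near an arbitrary degenerate point of a real analytic surface.

\subsection{The operator and the relevant exponents}

Let $S\not\equiv0$ be real analytic near the origin of $\R^2$, and let $\phi$ be smooth with small support. We study
\[Tf(x_1,x_2,x_3)=f*\mu(x_1,x_2,x_3)=\int f(x_1-x,\,x_2-y,\,x_3-S(x,y))\,\phi(x,y)\,dx\,dy. \tag{1.1}\]
Write $H$ for the Hessian determinant of $S$. After an affine change of variables, and leaving aside the classical nondegenerate case, we have
\[S(0,0)=0,\qquad \nabla S(0,0)=0,\qquad H(0,0)=0. \tag{1.2}\]
We allow $H\equiv0$. Let $\eta$ be the supremum of the $s$ for which
\[|\{(x,y)\in V:|S(x,y)|\le\delta\}|\le C_s\delta^s\qquad(\delta>0). \tag{1.3}\]
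This is a positive rational number, the same for all small neighborhoods $V$ of the origin [AGV]. By $(1.2)$ we have $|S|\lesssim x^2+|y|^3$ in suitable linear coordinates, so $\eta\le5/6$.

A \emph{series} will mean a convergent power series $f=\sum f_{\alpha j}x^\alpha u^j$ in $x^{1/N}$ and $u$, where $x>0$, possibly multiplied by a power of $x$. Its Newton polygon $N(f)$ is the convex hull of the quadrants $(\alpha,j)+[0,\infty)^2$ with $f_{\alpha j}\ne0$. For $B>0$ put
\[\ord_Bf=\min\{\alpha+Bj:f_{\alpha j}\neq0\}.\]
The terms attaining the minimum form the \emph{$B$-leading part} of $f$. Setting $x=1$ in it gives the \emph{$B$-leading polynomial}.

\begin{definition}
A \emph{chart} consists of linear coordinates $(x,y)$ on $\R^2$ and an arc $y=\gamma(x)$, $x>0$, where $\gamma$ is a real convergent Puiseux series with $\gamma(0)=0$. In a chart we write
\[\tilde S(x,u)=S(x,\gamma(x)+u)=g(x)+S^\flat(x,u),\qquad S^\flat(x,0)=0,\]
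and we set $e(B)=\ord_B\tilde S$ and $e^\flat(B)=\ord_BS^\flat$.
\end{definition}

\begin{definition}
For $2\le p<\infty$ let
\[\fs(p)=\min\Big\{\frac2p,\ \ \eta,\ \ \frac1p+\inf\frac{1+B-e(B)/p}{e^\flat(B)}\Big\}, \tag{1.4}\]
where the infimum is over all charts and all $B>0$. If $S^\flat\equiv0$, then $e^\flat=\infty$ and the quotient is zero. For $1<p<2$ let $\fs(p)=\fs(p')$.
\end{definition}

Since $e\le e^\flat$ and $\eta e\le1+B$, we have $\fs(p)\ge\min(\eta,1/p)$ for $p\ge2$.

\subsection{The $L^p$ to $L^p_s$ theorem}

\begin{theorem}
Assume $(1.2)$. There is a neighborhood $V$ of the origin such that the following hold for $\phi\in C_c^\infty(V)$ and $1<p<\infty$.
\begin{enumerate}
\item If $s<\fs(p)$, then $T$ is bounded from $L^p(\R^3)$ to $L^p_s(\R^3)$.
\item If $s>\fs(p)$, $\phi\ge0$ and $\phi(0,0)>0$, then $T$ is not bounded from $L^p(\R^3)$ to $L^p_s(\R^3)$.
\end{enumerate}
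The set $\mathcal P=\{(1/p,s):0<s<\fs(p)\}$ is an open convex polygon with rational vertices.
\end{theorem}

We make no claim for $s=\fs(p)$.

The closest earlier result is Theorem 1.1 of Greenblatt [G2]. Suppose $H\not\equiv0$, and let $\eta'$ be the exponent in $(1.3)$ for $H$. For $p\ge2$ that theorem gives boundedness when $s<\min(2/p,\,\eta,\,2\eta'/(1+2\eta'))$, and it is sharp if $\eta\le2\eta'/(1+2\eta')$. In the other cases Theorem 1.2 of [G2] enlarges the region by interpolating with the $L^2$ theory and with the range $s<\min(\eta,1/p)$ of [G1]. The examples of Section 2 show that the enlarged region can still be too small, even at a generic parabolic point. Convex surfaces are treated in [ISS] and [HHY]. The recent paper [G3] allows singular densities, in a range contained in $s<2/(3p)$.

Several ideas in the proof come from elsewhere. The decompositions of Section 3 are of the kind used by Phong and Stein [PhS] and by Ikromov, Kempe and M\"uller [IKM]. Section 4.4 adapts the two-case oscillatory integral argument of [G2], and the first half of Lemma 3.4 is a version of Theorem 3.5 and Lemma 3.6 there. Section 4.5 follows the method of Pramanik and Seeger [PrS] for space curves. To go beyond interpolation between $L^2$ and $L^\infty$ we use the wave envelope inequality of Guth, Wang and Zhang [GWZ]. Buschenhenke, Dendrinos, Ikromov and M\"uller [BDIM] earlier applied the methods of [GWZ] to oscillatory multipliers near a cone, for the study of maximal averages.

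\subsection{The $L^p$ to $L^q$ theorem}

Let $\mathcal P'$ be the image of $\mathcal P$ under $(X,Y)\mapsto(\frac{X+Y}{1+Y},\frac X{1+Y})$. The Newton distance $d(S)$ is the least $d$ with $(d,d)\in N(S)$.

\begin{theorem}
In the setting of Theorem 1.1, $T$ is bounded from $L^p(\R^3)$ to $L^q(\R^3)$ for $(1/p,1/q)\in\mathcal P'$. Suppose also that $\phi\ge0$, $\phi(0,0)>0$, and $\eta=1/d(S)$ in some linear coordinates. Then boundedness fails for $1<p,q<\infty$ with $(1/p,1/q)$ outside the closure of $\mathcal P'$.
\end{theorem}

The sharp result in Theorem 1.5 of [G2] needs the further hypothesis $\eta\le2\eta'/(1+2\eta')$. For mixed homogeneous polynomials the $L^p$ to $L^q$ region was found by Schwend [Sch].

\section{Computing the exponent $\fs(p)$}

\subsection{Reduction to finitely many charts}

A \emph{horn} is a set $\{x>0,\ |y-cx^m|\le2\rho x^m\}$ in some linear coordinates, where $m\ge0$ is rational and $\rho$ is small. If $m>0$, let $a=\ord_mS$ and let $P$ be the $m$-leading part of $S$. We use $m=0$ only when $S$ is $x^a$ times a unit, and then $c=0$ and $P$ is the $x^a$ term of $S$. Since $|S|\lesssim x^a$ on the horn,
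\[\eta\le(1+m)/a. \tag{2.1}\]
Write $H_P$ for the Hessian determinant of $P$. Three kinds of horns will occur.
\begin{itemize}
\item \emph{Cylindrical:} $P_y(1,c)=0\ne P_x(1,c)$, $a\ge2$, and $P$ depends on $y$ unless $m=0$.
\item \emph{Conical:} $m>1$, $P$ is not a monomial, $P_x(1,c)P_y(1,c)\neq0$, and $H_P(1,c)=0$ but $H_P\not\equiv0$.
\item \emph{Singular:} $m>1$, $c\neq0$, $\nabla P(1,c)=0$, and $H_P\not\equiv0$.
\end{itemize}
By Euler's identity, $P(1,c)\neq0$ in a cylindrical horn, while in a singular horn $c$ is a zero of $P(1,\cdot)$ of some order $n\ge2$.

The \emph{arcs of a horn} are $cx^m$ and the real parts of those Puiseux roots $y_l(x)$ of $H$ that satisfy $y_l-cx^m=o(x^m)$. If $H\equiv0$ we take no roots. For a singular horn we also use the roots of $S_{yy}$ in the same way. Each arc gives a chart, and we let $b\in(0,\infty]$ be the order of vanishing of $S_y(x,\gamma(x))$.

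In a cylindrical horn we arrange that
\[b\neq a-1. \tag{2.2}\]
This is automatic for $m\le1$, since $b>a-m$ if $m>0$ and $b\ge a$ if $m=0$. If $m>1$ and $b=a-1$, choose $k$ so that $S_y+kS_x=o(x^{a-1})$ along the arc, and use the coordinates $(x-ky,y)$ for that arc. This shear does not change $m,c,a$ or $P$. We call the resulting charts the \emph{charts of the horn}.

Lemma 3.1 constructs an explicit finite family of horns, and we will prove the following along with Theorem 1.1.

\begin{theorem}
The value of $(1.4)$ is unchanged if the infimum is restricted to the charts of the cylindrical horns of Lemma 3.1 and to $B>m$. For these, $e(B)=a$.
\end{theorem}

As $e^\flat$ is piecewise linear, only its break points and the limits $B\to m$ and $B\to\infty$ matter. Each gives a line in the $(1/p,s)$ plane with rational coefficients and slope in $[0,1]$. This proves the last sentence of Theorem 1.1.

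\subsection{Examples}

We take $p\ge2$ throughout.

\medskip\noindent{\bf Example 1.} Let $S=x^2+y^3+x^ky$ with $k\ge2$, so that $\eta=5/6$ and $\eta'=1$. The only horns surround the two halves of the $x$ axis. They are cylindrical, with $m=2/3$ and $a=2$. Their arcs are $O(x^{2k-2})$, and $e^\flat(B)=\min(3B,k+B)$. The break point $B=k/2$ gives
\[\fs(p)=\min\Big\{\frac2p,\ \frac13+\frac1p+\frac2{3k}\Big(1-\frac2p\Big)\Big\}.\]
For every $k$, [G2] gives $s<\min(2/p,1/3+1/p)$. When $k=2$, which models a generic parabolic point, $\fs(p)=2/p$ exactly for $p\ge5/2$, whereas [G2] reaches this value for $p\ge3$. The example also shows that $\eta$, $\eta'$ and $N(S)$ together do not determine $\mathcal P$.

\medskip\noindent{\bf Example 2.} Let $S=(y-x^k)^n$ with $k,n\ge2$, so that $\eta=1/n$. The cylindrical horns surround the $y$ axis, which is their only arc. They have $m=1/k$, $a=n$ and $e^\flat(B)=n-1+kB$. Hence
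\[\fs(p)=\min\{2/p,\ 1/n,\ 1/p+1/k\}.\]
Example 4 of [G2] settles $k\le2n$. For $k>2n$ the polygon has a vertex at $(1/n-1/k,1/n)$, outside the closure of the region obtained there.

\medskip\noindent{\bf Example 3.} The graph of $S=x^2/(1+y)$ is part of a cone, and $H\equiv0$. Here $m=0$, $a=2$ and $e^\flat(B)=2+B$, so $\fs(p)=\min(2/p,1/2)$. At $p=4$ this is an estimate of cone multiplier type, which explains the role of [GWZ].

\section{Resolution of singularities and the resulting inequalities}

For a series $f$ and $0<r,w<1$, put $f^*=f^*(r,w)=\max\{r^\alpha w^j:f_{\alpha j}\ne0\}$, with $0^*=0$. Thus $f^*(r,r^B)=r^{\ord_Bf}$. We have $(f_1f_2)^*=f_1^*f_2^*$ and $(f_1+f_2)^*\le\max(f_1^*,f_2^*)$, with equality if $f_1^*\ne f_2^*$.

Let $\mathcal Q=[\frac14,4]\times[-4,4]$. A nonzero series is a finite sum of distinct monomials times units. So as $r,w\to0$,
\[\frac{f(rt,wv)}{f^*}=\sum\frac{r^\alpha w^j}{f^*}f_{\alpha j}t^\alpha v^j+o(1)\quad\text{in }C^\infty(\mathcal Q), \tag{3.1}\]
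with a fixed finite sum. The left side is therefore bounded in $C^\infty(\mathcal Q)$, and its maximum modulus is comparable to $1$. Each subsequential limit is a vertex monomial or a dilate of an edge polynomial of $N(f)$.

A \emph{piece} with dimensions $r,w$ in a chart is a function $\chi(t,v)$ of the variables defined by $x=rt$, $y=\gamma(rt)+wv$. We require that $\chi$ be supported in $[\frac13,3]\times[-3,3]$ and lie in a fixed bounded subset of $C^\infty$. Fix an even $\chi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $\chi_1(u)=\chi_0(u)-\chi_0(2u)$.

\subsection{Decomposition into horns}

\begin{lemma}
There are finitely many cylindrical, conical and singular horns with the following property. If $\rho$ is small, and then the support of $\phi$ is small enough, $\phi$ is almost everywhere the sum of the functions
\[\phi\,\chi_0\big((y-cx^m)/(\rho x^m)\big)1_{x>0}, \tag{3.2}\]
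one for each horn, and of \emph{nondegenerate pieces}. These pieces belong to finitely many charts with $\gamma=0$, and there are boundedly many for each dyadic pair $(r,w)$. On their supports the Hessian determinant of $S(rt,wv)/S^*$ is uniformly bounded away from zero.
\end{lemma}

\begin{proof}
Let $S_o$ be the homogeneous part of $S$ of lowest degree. Suppose first that $S_o$ is a multiple of a power of a linear form, which we take to be $y$. If $N(S)$ has no bounded edge, then $S$ is $S_o$ times a unit, and two horns with $m=0$ account for all of $\phi$. Otherwise the bounded edges have slopes $-1/m$ with $m>1$. Let $m_1$ correspond to the top edge. Its polynomial has no term linear in $x$, so the sets $\{\pm y>0,\ |x|\le2\rho|y|^{1/m_1}\}$ are cylindrical horns with $\pm y$ as first coordinate. The regions $\{\pm x>0,\ |y|\le C|x|^{m_1}\}$ remain.

If $S_o$ is not of this form, its Hessian determinant vanishes on only finitely many rays. Outside narrow sectors around them, a dyadic decomposition with $r=w$ gives nondegenerate pieces. Take one of the rays as the positive $x$ axis. If $S_o(1,0)\ne0$, choose the $y$ axis so that $\partial_yS_o(1,0)=0$. The sector is then a cylindrical horn with $m=1$. If $S_o(1,0)=0$, there remains a sector $\{x>0,\ |y|\le c_0x\}$ in which the Hessian determinant of $S_o$ vanishes only for $y=0$.

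In each remaining region, reflected so that $x>0$, decompose dyadically with $x\sim r$ and $|y|\sim w$. If $N(S)$ reaches the horizontal axis along an edge of slope $-1/m$, stop at $w\sim r^m$, so that the last piece covers $y=0$. By $(3.1)$, every limit of $S(rt,wv)/S^*$ along these pieces is of one of three types:
\begin{itemize}
\item a multiple of $t^\alpha v^j$ with $\alpha,j\ge1$, considered for $|v|\sim1$;
\item a dilate of $S_o$, considered where its Hessian determinant is nonzero;
\item a dilate of the polynomial $P$ of an edge with $m>1$.
\end{itemize}
The first two are nondegenerate. In the third case $H_P\not\equiv0$. Indeed, if the top vertex of the edge is off the vertical axis, its monomial contributes a nonzero term of highest $y$-degree to $H_P$. Otherwise $P=c_1y^i+c_2x^\alpha y^j+\cdots$ in increasing powers of $x$, with $i,\alpha\ge2$, and the $x^{\alpha-2}$ term of $P_{xx}P_{yy}$ cannot cancel.

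Place a horn at each real zero $c$ of $H_P(1,\cdot)$, including $c=0$ only when $P(1,0)\ne0$. Away from these horns, compactness gives the lower bound in the lemma. The existence of a zero forces $\deg_yP\ge2$, since otherwise $H_P=-P_{xy}^2$ is a monomial in $x$. Hence
\[a\ge2m. \tag{3.3}\]
Such a horn is of one of our three kinds unless $P_x(1,c)=0\ne P_y(1,c)$. In that case $c\ne0$, and we use the coordinates $(y\operatorname{sgn}c,\,x)$ instead. This gives a cylindrical horn, with $m,a$ replaced by $1/m$ and $a/m\ge2$.
\end{proof}

\subsection{Decomposition of a horn into strips}

Write $\tilde H(x,u)=H(x,\gamma(x)+u)$. The chain rule gives
\[\tilde H=\tilde S_{uu}\,\mathcal A-\tilde S_{xu}^2,\qquad \mathcal A=\tilde S_{xx}-\gamma''\tilde S_u. \tag{3.4}\]
In any chart we use the following functions of $(r,w)$:
\[h_0=g^*,\quad h_1=r^bw,\quad h_2=w^2\tilde S_{uu}^*,\quad h'=\max(h_1,h_2)=(S^\flat)^*,\quad \Delta=r^2w^2\tilde H^*.\]

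\begin{lemma}
Let $\rho$ and $r$ be small, and let $0<\bar w\le\rho r^m$. The product of $(3.2)$ with $\chi_1(x/r)$ is a sum of $O(|\log\bar w|^C)$ pieces in the charts of the horn, with $\bar w\le w\le C\rho r^m$. On the support of a piece with $w>\bar w$ we have $|H|\sim\tilde H^*$, and in a singular horn also $|S_{yy}|\sim\tilde S_{uu}^*$.
\end{lemma}

\begin{proof}
For each arc $\gamma_i$ of the horn, write
\[1=\chi_0\big((y-\gamma_i)/\bar w\big)+\sum_{w_i=2\bar w,4\bar w,\dots}\chi_1\big((y-\gamma_i)/w_i\big),\]
and assign $w_i=\bar w$ to the first term. Multiply these partitions of unity. In a nonzero term let $w$ be the least $w_i$, and let $\gamma$ be the corresponding arc. Then $(\gamma-\gamma_i)^*\lesssim w_i$ for every $i$, so by $(3.1)$ all the factors are uniformly smooth in $(t,v)$.

By the theorems of Weierstrass and Puiseux, a nonzero $H$ is a unit times $x^\alpha\prod_l(y-y_l(x))$. If $w>\bar w$, then $|y-y_l(x)|\ge w/2$ on the support. For roots used to define arcs this follows from the cutoffs, and for the others from $|y-y_l|\gtrsim r^m$. Thus $|y-y_l(x)|\sim w+|\gamma(r)-y_l(r)|$ on the support, and the upper bound holds on all of $\mathcal Q$. So $|H|$ is comparable on the support to its maximum on $\mathcal Q$. The same argument applies to $S_{yy}$.

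Finally, suppose the arc needs the shear of Section 2.1, and let $\gamma_{\rm new}$ be defined by $\gamma_{\rm new}(x-k\gamma(x))=\gamma(x)$. The new variables are
\[t-ky/r\qquad\text{and}\qquad v\Big(1+k\int_0^1\gamma_{\rm new}'(x-k\gamma(x)-\theta kwv)\,d\theta\Big).\]
Since $m>1$, they differ from $(t,v)$ by $o(1)$ in $C^\infty$, and the conclusions persist.
\end{proof}

\subsection{Inequalities between the sizes}

From here through Section 4.5 we assume that $p\ge2$ and $0<s<\min(2/p,\eta)$. If $s>1/p$, we also assume that in every chart of a cylindrical horn
\[1+B\ge a/p+(s-1/p)\,e^\flat(B)\qquad(B>m). \tag{3.5}\]

\begin{lemma}
In a chart of a cylindrical or conical horn, let $w<r^m$, $h=r^a$ and $h''=\Delta/h$. Then
\[rw\le h^{1/p}(h')^{s-1/p}\qquad\text{if }s>1/p, \tag{3.6}\]
\[rw\le h^{1/p}(h')^{1/2-1/p}(h'')^{s-1/2}\qquad\text{if }s>1/2. \tag{3.7}\]
\end{lemma}

\begin{proof}
In a cylindrical horn $(3.6)$ restates $(3.5)$. In a conical horn $h'=hw/r^m$, and $(3.6)$ follows from $(2.1)$, also for $w=r^m$. Now let $s>1/2$. Then $p<4$, and $m>0$ by $(2.1)$.

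\emph{Conical horns.} Let $K-2$ be the order of the zero $c$ of $H_P(1,\cdot)$. The $m$-leading part of $\tilde H$ is $H_P(x,cx^m+u)$, which has weight $2a-2-2m$ and contains a term in $u^{K-2}$. So for $w=Lr^m$ we have $h'=Lh$ and $h''\ge L^Kh$. Thus $(3.7)$ follows from $(2.1)$ once we know that
\[K(s-1/2)\le1/2+1/p. \tag{3.8}\]
The weight of $H_P$ gives $Km\le2a-2$. If $a\ge4$, then $(2.1)$ and $(3.3)$ give
\[K\Big(s-\frac12\Big)\le\Big(1-\frac1a\Big)\Big(2-\frac{a-2}m\Big)\le\Big(1-\frac1a\Big)\frac4a\le\frac34,\]
which implies $(3.8)$. If $a<4$, then $1<m<2$. The $x$-exponents in $P$ differ by multiples of the numerator of $m$, which is at least $3$. This forces $P=c_1x^3+c_2y^2$, and then $H_P(1,\cdot)$ has no zero. So this case does not occur.

\emph{Cylindrical horns.} For $B>m$ we have $e^\flat(B)>a+B-m$. Hence the $B$-leading part of $\mathcal A$ is that of $g''$. If $h_2\ge h_1$ at $w=r^B$, then $(3.4)$ shows that the leading part of $\tilde H$ is that of $g''\tilde S_{uu}$. In this case $h''=h'$, and $(3.7)$ is $(3.6)$.

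It remains to treat $h_1>h_2$. At $w=r^m$ we have $h_2=h>h_1$. So there is a unique $B>m$ with $h_1=h_2$ at $w=r^B$, and $e^\flat(B)=b+B>a$. Let $u^K$ be the lowest power with $K\ge2$ in the $B$-leading part of $S^\flat$. Then $b+B\ge KB$, and the $B$-leading part of $\tilde H$ contains a term in $u^{K-2}$. For $w=Lr^B$ with $L<1$ we get $h'=Lr^{b+B}$ and $h''\ge L^Kr^{b+B}$. By $(3.5)$ it again suffices to prove $(3.8)$.

If $K=2$, then $(3.8)$ follows from $s<2/p$ and $p\ge2$. If $K\ge3$, we claim that $b\ge2$. Given this and $a\ge2$, $(3.5)$ yields
\[1+B\ge\frac ap+\Big(\frac12-\frac1p\Big)(b+B)+\Big(s-\frac12\Big)(b+B)\ge1+\Big(\frac12-\frac1p\Big)B+\Big(s-\frac12\Big)KB,\]
which is $(3.8)$.

To prove the claim, suppose $b<2$. The $B$-leading polynomial $Q$ of $\tilde S_u$ has degree at least $2$, and $Q(0)\ne0=Q'(0)$. Let $\beta$ be the smaller of $B$ and the order of $\gamma$, and write $\gamma=c_1x^\beta+o(x^\beta)$. The $\beta$-leading part of the analytic function $S_y(x,y)$ has weight at most $b$, so it involves only $x^0$ and $x^1$. Its leading polynomial $Q_1$ thus has at most two terms, and the nonzero roots of $Q_1$ are simple. The $\beta$-leading polynomial of $\tilde S_u$ is $Q_1(c_1+u)$.

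If $\beta<B$, then $c_1\ne0$, and $\deg Q$ is at most the order of $Q_1$ at $c_1$. This is impossible. So $\beta=B$ and $Q(u)=Q_1(c_1+u)$. A nonconstant monomial has no nonzero critical value, so the leading part of $S_y$ has two terms, $y^i$ and $xy^j$. Then $b/B=i$ and $1/B=i-j$ are integers. As $b+B>a\ge2$, this gives $b\ge2$, a contradiction.
\end{proof}

In a singular horn $a\ge nm$. If $m$ is not an integer then $a\ge2nm$, since the roots of $P(1,\cdot)$ are preserved under multiplication by a nontrivial root of unity. In both cases $(2.1)$ gives
\[s<\eta\le3/(2n). \tag{3.9}\]

\begin{lemma}
In a chart of a singular horn, let $w<r^m$, $h=\max(h_0,h')$ and $h_\sharp=\max(h_1,h^{1/3}h_2^{2/3})$. Then $rw\lesssim h_\sharp^s$. If $h_1=0$ or $(n+1)s\le2$, then also $rw\lesssim\Delta^{s/2}$.
\end{lemma}

\begin{proof}
The lowest power of $u$ in the $m$-leading part of $\tilde S$ is $u^n$. So for $B>m$ the $B$-leading polynomial of $\tilde S_{uu}$ has degree at most $n-2$. Consequently $h_2(r,Lw)\ge L^nh_2(r,w)$ for $L\le1$.

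If $h=h'$, then $h_\sharp=h$, and $rw\lesssim h^s$ by $(1.3)$ and $(3.1)$. Otherwise $h=h_0<r^a$, and there is a $w_1\in(w,r^m)$ with $h'(r,w_1)=h$. Again $rw_1\lesssim h^s$. With $L=w/w_1$, either $h_1=Lh$ or $h_2\ge L^nh$. Hence $h_\sharp\ge L^{2n/3}h$, and $(3.9)$ gives $h_\sharp^s\ge Lh^s\gtrsim rw$.

For the second assertion put $\Psi=r^m/w>1$. Suppose first that $\Psi h_2^2>h_1^2$, so that $\Psi h_2^2>(h')^2$ and $\Psi h_2>h'$. In $\mathcal A_u=\tilde S_{xxu}-\gamma''\tilde S_{uu}$ the second term dominates, so
\[r^2\mathcal A^*\ge r^2w\mathcal A_u^*=\Psi h_2.\]
By $(3.4)$, $\Delta=h_2r^2\mathcal A^*\ge\Psi h_2^2>(h')^2$. If $h\le\Psi h'$, it follows that
\[\Delta\ge(\Psi h_2^2)^{2/3}(h')^{2/3}\ge h^{2/3}h_2^{4/3}.\]
If $h>\Psi h'$, then $g''$ dominates $\mathcal A$, and $\Delta=hh_2$. In both cases $\Delta\ge h_\sharp^2$, and the first assertion applies.

Now suppose $\Psi h_2^2\le h_1^2$. The ratio $\Psi h_2^2/h_1^2$ is strictly increasing in $w$ and exceeds $1$ at $w=r^m$. So it equals $1$ at some $w_2=r^B\ge w$ with $B>m$. By continuity $rw_2\lesssim\Delta(r,w_2)^{s/2}$. It suffices to show that the $B$-leading polynomial of $\tilde H$ vanishes at $0$ to order at most $n-1$. For then $\Delta(r,Lw_2)\ge L^{n+1}\Delta(r,w_2)$, and $(n+1)s\le2$ finishes the proof.

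At $w_2$ we have $h_2<h_1<\Psi h_2$. So the leading polynomial of $\tilde S_{xu}$ is a constant $c_2\ne0$, and $-\gamma''\tilde S_{uu}$ still dominates $\mathcal A_u$. If $r^2\mathcal A^*>\Psi h_2$, the leading polynomial of $\mathcal A$ is constant, and that of $\tilde H$ has degree at most $n-2$. Otherwise the leading polynomials of $\tilde S_{uu}$ and $\mathcal A$ are $Q'$ and $-c_1Q$, where $c_1=cm(m-1)\neq0$ and $1\le\deg Q\le n-1$. That of $\tilde H$ is then $-c_1QQ'-c_2^2$. If this were $O(u^n)$, we would have $Q(0)\ne0$ and
\[Q(u)=\pm\big(Q(0)^2-2c_2^2u/c_1\big)^{1/2}+O(u^{n+1}).\]
The coefficient of $u^n$ on the right is nonzero, which contradicts $\deg Q\le n-1$.
\end{proof}

\section{The proofs of the theorems}

\subsection{Reduction to a single piece}

For a measure $\nu$, let $\|\nu\|_{p,\lambda}$ be the $L^p$ multiplier norm of $\hat\nu(\xi)\chi_1(\xi_3/\lambda)$. Fix a small $\varepsilon>0$ and put $R=\lambda^\varepsilon$. We write $X\lessapprox Y$ if $X\le C_\varepsilon R^CY$ with $C$ independent of $\varepsilon$. Under the assumptions of Section 3.3 we will show that for large $\lambda$
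\[\|\mu\|_{p,\lambda}\lessapprox\lambda^{-s}. \tag{4.1}\]
If $V$ is small, $\hat\mu$ and its derivatives decay rapidly where $|\xi_1|+|\xi_2|\ge|\xi_3|$. So summing $(4.1)$ over dyadic $\lambda$ shows that $T$ maps $L^p$ to $L^p_{s'}$ for every $s'<s$. With duality, this proves part 1 of Theorem 1.1, even with the restricted infimum of Theorem 2.1.

By symmetry we take $\xi_3>0$, and we write $\xi=\xi_3(-\omega,-\sigma,1)$. An error is \emph{negligible} if its multiplier is uniformly $O(\lambda^{-N})$ for every $N$. All kernels below have total variation $O(\lambda^C)$, so by interpolation negligible errors can be ignored for $2\le p<\infty$. For stationary phase with parameters and van der Corput's lemma, see [St, Chapter VIII].

Apply Lemma 3.1, and decompose each horn dyadically with $x\sim r$. The parts with $r<1/\lambda$, and the nondegenerate pieces with $w<1/\lambda$, have total mass $O(1/\lambda)$. We discard them. After Lemma 3.2 is applied there will be $O(\log^C\lambda)$ pieces. So it suffices to prove $(4.1)$ for the measure $\mu_\chi$ of a single piece.

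For a nondegenerate piece, stationary phase gives $\|\mu_\chi\|_{2,\lambda}\lesssim rw(1+\lambda S^*)^{-1}$. Its mass is $O(rw)$, so interpolation and $(1.3)$ give
\[\|\mu_\chi\|_{p,\lambda}\lesssim rw(1+\lambda S^*)^{-2/p}\le rw(\lambda S^*)^{-s}\lesssim\lambda^{-s}. \tag{4.2}\]

\subsection{An $L^4$ estimate for a model strip}

The next result is Theorem 1.3 of [GWZ] for the circular cone. The uniform version for general cones is Theorem 2 in the appendix of Maldague [M]; see also [GGM, Theorem 6]. We state it after a dilation, in our coordinates.

\begin{theorem}{\rm [GWZ], [M]}
Let $G$ range over a bounded set of smooth functions on a bounded interval, with $|G''|\ge c_0>0$. Put ${\bf n}(\omega)=(-\omega,-G(\omega),1)$. Let $0<\kappa\le1$, and let $I$ run over dyadic intervals of a fixed length comparable to $\kappa^{1/2}$. Suppose $\hat F_I$ is supported in
\[\theta_I=\{\xi:\xi_3\sim\Lambda,\ \omega\in2I,\ |\sigma-G(\omega)|\le C\kappa\}.\]
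For a dyadic interval $J$ with center $\omega_J$ and length $\ell\in[|I|,1]$, tile $\R^3$ by translates $U$ of
\[U_J=\{X:|{\bf n}^{(k)}(\omega_J)\cdot X|\le\ell^{2-k}/(\Lambda\kappa),\ k=0,1,2\}.\]
Then for every $\varepsilon>0$,
\[\Big\|\sum_IF_I\Big\|_4^4\le C_\varepsilon\kappa^{-\varepsilon}\sum_J\sum_U|U|^{-1}\Big(\int_U\sum_{I\subset J}|F_I|^2\Big)^2. \tag{4.3}\]
\end{theorem}

We use two elementary facts alongside it. First, H\"older's inequality turns $(4.3)$ into
\[\Big\|\sum_IF_I\Big\|_4\le C_\varepsilon\kappa^{-1/8-\varepsilon}\Big(\sum_I\|F_I\|_4^4\Big)^{1/4}. \tag{4.4}\]
Second, let $f_J$ be a smooth Fourier projection of $f$ adapted to $\{\xi_3\sim\Lambda,\ \omega\in3J\}$. Interpolation between $L^2$ and $L^\infty$ gives
\[\sum_{|J|=\ell}\|f_J\|_4^4\lesssim\|f\|_4^4. \tag{4.5}\]

Our model strip is as follows. Let $z(t)$, $\psi(t)$ and $F(t,v)$ be bounded in $C^\infty(\mathcal Q)$, let $0<\tau\le1$, and let $\chi$ be as in the definition of a piece. Let $\nu$ be the image of $\chi\,dt\,dv$ under
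\[X(t,v)=\big(t,\ \psi(t)+\tau v,\ z(t)+\tau F(t,v)\big). \tag{4.6}\]
On this surface $dX_3=\Omega\,dX_1+\Sigma\,dX_2$, where $\Sigma=F_v$ and $\Omega=z'+\tau F_t-F_v\psi'$. Put
\[A=z''+\tau F_{tt}-F_v\psi''=\Omega_t+\Sigma_t\psi',\qquad \mathcal H=AF_{vv}-\tau F_{tv}^2=\Omega_t\Sigma_v-\Omega_v\Sigma_t.\]

\begin{lemma}
Let $\Lambda\le\lambda$, $\kappa\lesssim1$ and $\Lambda\tau\kappa\ge R$. Suppose that $|A|,|\Omega_t|\gtrsim1$ on $\mathcal Q$ and that $\mathcal H/\kappa$ is bounded in $C^\infty(\mathcal Q)$. Suppose also that either $\Lambda\tau\kappa\lessapprox1$, or $|\mathcal H|\gtrsim\kappa$ on the support of $\chi$. Then
\[\|\nu\|_{2,\Lambda}\lessapprox M:=\Lambda^{-1}(\tau\kappa)^{-1/2}. \tag{4.7}\]
If in addition $\kappa\gtrsim1$, or $|\Omega_t\Sigma_{tt}-\Sigma_t\Omega_{tt}|\gtrsim1$ on $\mathcal Q$, then
\[\|\nu\|_{4,\Lambda}\lessapprox\Lambda^{-1/2}\tau^{-1/4}. \tag{4.8}\]
\end{lemma}

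\begin{proof}
\emph{Step 1: the multiplier.} By a partition of unity, assume that $\chi$ is supported in a square of small fixed size around a point $(t_0,v_0)$ of its original support. The phase of $\hat\nu$ is $-\xi_3\Phi$, where $\Phi=X_3-\omega X_1-\sigma X_2$ satisfies
\[\Phi_v=\tau(\Sigma-\sigma),\qquad\Phi_t=\Omega-\omega+(\Sigma-\sigma)\psi'.\]
Since $\Lambda\tau\gtrsim R$, integration by parts in $v$ or $t$ shows that $\hat\nu$ is negligible unless $(\omega,\sigma)$ is in a small fixed neighborhood of $(\Omega,\Sigma)(t_0,v_0)$. There $\Phi_{tt}$ is close to $A$, so $\Phi$ has a nondegenerate critical point $t^*(v,\omega,\sigma)$ in $t$. Stationary phase gives
\[\hat\nu(\xi)=\Lambda^{-1/2}\int e^{-i\xi_3\Theta(v)}\mathfrak a(v,\xi)\,dv,\qquad\Theta'(v)=\tau(\Sigma(t^*,v)-\sigma),\]
with $\mathfrak a$ compactly supported and uniformly smooth in $v$.

Write $\Sigma=\mathcal G(\Omega,v)$ and $G(\omega)=\mathcal G(\omega,v_0)$. Then
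\[\mathcal G_\omega=\Sigma_t/\Omega_t,\qquad\mathcal G_v=\mathcal H/\Omega_t,\qquad1+\mathcal G_\omega\psi'=A/\Omega_t. \tag{4.9}\]
In particular $(\mathcal G-G)/\kappa$ is uniformly smooth. At $t^*$ we have $\Omega-\omega=-(\Sigma-\sigma)\psi'$. Hence $(\Sigma-\sigma)(1+\overline{\mathcal G}_\omega\psi')=\mathcal G(\omega,v)-\sigma$, where $\overline{\mathcal G}_\omega$ is the mean of $\mathcal G_\omega(\cdot,v)$ between $\omega$ and $\Omega$. By $(4.9)$,
\[\Theta'(v)=\tau E\cdot(\mathcal G(\omega,v)-\sigma)\]
with $E$ uniformly smooth and $|E|\sim1$.

Integration by parts now shows that $\hat\nu$ is negligible for $|\sigma-G(\omega)|\ge C\kappa$. On the remaining set, $\Theta'/(\tau\kappa)$ is uniformly smooth. If $|\mathcal H|\gtrsim\kappa$, then $|\Theta'|+|\Theta''|\gtrsim\tau\kappa$, and van der Corput's lemma gives $(4.7)$. If $\Lambda\tau\kappa\lessapprox1$, the bound $\Lambda^{-1/2}$ already gives $(4.7)$. When $\kappa\gtrsim1$, interpolation with $L^\infty$ proves $(4.8)$. So from now on $\kappa$ is small and $|G''|\gtrsim1$.

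\emph{Step 2: planks.} Up to a negligible error, our operator is $\sum_I\nu*\Pi_If$, where $\Pi_I$ has a smooth multiplier adapted to $\theta_I$. The kernel of $\Pi_I$ is $L^1$ normalized and decays rapidly off $U_I$, and $U_I\subset CU_J$ for $I\subset J$.

Let $\nu_I=\chi_0((\Omega-\omega_I)/(C_1\kappa^{1/2}))\nu$ with $C_1$ large. For $\xi\in\theta_I$, Step 1 gives $\Omega(t^*,v)=\omega+O(\kappa)$. So $|t-t^*|\gtrsim\kappa^{1/2}$ on the support of $\nu-\nu_I$, and each integration by parts in $t$ gains $(\Lambda\kappa)^{-1}\le R^{-1}$. We may therefore replace our operator by $\sum_IF_I$, where $F_I=\nu_I*\Pi_If$. The multipliers of these terms are $\lessapprox M$ and have boundedly overlapping supports.

\emph{Step 3: a covering.} Let $E_J$ be the union of the supports of the $\nu_I$ with $I\subset J$. We claim that $E_J$ is covered by $O(\mathcal N)$ translates of $U_J$, where
\[\mathcal N=\Lambda^2\tau\kappa^2.\]
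Note that $\mathcal N$ does not depend on $\ell=|J|$.

Put $Y=-{\bf n}'(\omega_J)\cdot X=t+G'(\omega_J)(\psi(t)+\tau v)$. By $(4.9)$, $|Y_t|\sim1$ near $(t_0,v_0)$, so $(Y,v)$ are coordinates there. In these coordinates $\partial_YX_2=O(1)$ and $\partial_vX_2=O(\tau)$. On the curve $\Omega=\omega_J$ we have $G'(\omega_J)=\Sigma_t/\Omega_t+O(\kappa)$, so along this curve
\[\frac{dY}{dv}=-\frac{\Omega_vA}{\Omega_t^2}+\frac{\tau\Sigma_t}{\Omega_t}+O(\kappa)=\frac{\psi'\mathcal H}{\Omega_t^2}+O(\kappa)=O(\kappa).\]
Thus $E_J$ lies in the image of a rectangle $\{|Y-Y_J|\lesssim\ell\}$ in the $(Y,v)$ plane, on which $|\Omega-\omega_J|\lesssim\ell$. Since $\kappa\lesssim\ell^2$, on this rectangle
\begin{align*}
d({\bf n}(\omega_J)\cdot X)&=(\Omega-\omega_J)\,dY+\big(\Sigma-G(\omega_J)-G'(\omega_J)(\Omega-\omega_J)\big)\,dX_2\\
&=O(\ell)\,dY+O(\ell^2)\,dX_2.
\end{align*}
Cut the rectangle into $O(\mathcal N)$ cells with sides $\ell/(\Lambda\kappa)$ in $Y$ and $1/(\Lambda\tau\kappa)$ in $v$. On a cell, $X_2$, $Y$ and ${\bf n}(\omega_J)\cdot X$ vary by at most $C/(\Lambda\kappa)$ times $1$, $\ell$ and $\ell^2$ respectively. As ${\bf n}''\cdot X=-G''X_2$, the claim follows.

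\emph{Step 4: summation.} Fix $J$, and consider the linear map $f\mapsto(F_I|_U)_{I\subset J,\,U}$ from $L^q$ to $\ell^q_U(L^2(U;\ell^2_I))$. For $q=2$ its norm is $\lessapprox M$, by Plancherel's theorem. Up to rapidly decaying tails, $F_I|_U$ depends only on the values of $f$ on $U-E_J-RU_J$. By Step 3 this set has measure $\lessapprox\mathcal N|U|$. So the $L^2$ bound shows that the norm for $q=\infty$ is $\lessapprox M(\mathcal N|U|)^{1/2}$.

Interpolating to $q=4$, and replacing $f$ by $f_J$, we obtain
\[\sum_U|U|^{-1}\Big(\int_U\sum_{I\subset J}|F_I|^2\Big)^2\lessapprox M^4\mathcal N\|f_J\|_4^4=\Lambda^{-2}\tau^{-1}\|f_J\|_4^4.\]
Now $(4.3)$ and $(4.5)$ give $(4.8)$.
\end{proof}

\subsection{Bounds for cylindrical and conical horns}

Fix $r$, and let $h=r^a$ and $\Lambda=\lambda h$. If $\Lambda\le R^3$, the part of the horn with $x\sim r$ has mass $\lesssim r^{1+m}\le h^s\lessapprox\lambda^{-s}$. Otherwise apply Lemma 3.2 with $\bar w=R^2r^m/\Lambda$. For a resulting piece put
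\[k'=\max(h',R/\lambda),\qquad k''=\max(h'',R/\lambda),\qquad\tau=k'/h,\qquad\kappa=k''/k',\]
where $h''=\Delta/h$. The linear map $(x,y,x_3)\mapsto(x/r,\tau y/w,x_3/h)$ carries $\mu_\chi$ to $rw\,\nu$, where $\nu$ is as in $(4.6)$ with
\[z=g(rt)/h,\qquad\psi=\tau\gamma(rt)/w,\qquad F=S^\flat(rt,wv)/k'. \tag{4.10}\]
Thus $\|\mu_\chi\|_{p,\lambda}=rw\|\nu\|_{p,\Lambda}$, and
\[\Omega=rS_x/h,\qquad\Sigma=wS_y/k',\qquad\mathcal H=r^2w^2H/(hk').\]

We check the hypotheses of Lemma 4.2. Here $o(1)$ refers to $C^\infty(\mathcal Q)$ as $r+w/r^m+1/R\to0$. Such terms are made small by taking $\lambda$ large and by choices of $\rho$ and $V$ that depend only on $S$.

Every monomial of $S^\flat$ has $\alpha+mj\ge a$ and $j\ge1$, so $h'\le hw/r^m$. Hence $\tau\le w/r^m$, and $z,\psi,F$ are bounded in $C^\infty$. Then $\mathcal H$ is bounded, so $\kappa\lesssim1$. By $(3.1)$, $\mathcal H/\kappa$ is bounded in $C^\infty$. Next, $\Lambda\tau\kappa=\lambda k''\ge R$. This quantity is $\lesssim R^2$ if $w=\bar w$ or $k''>h''$. In the remaining case Lemma 3.2 gives $|\mathcal H|\sim\kappa$ on the support. Also $\Omega=P_x(1,c)t^{a-1}+o(1)$, so $|\Omega_t|\gtrsim1$. It remains to check $|A|\gtrsim1$ and the extra hypothesis for $(4.8)$.

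In a conical horn $k'=h'=hw/r^m$, so $\psi=ct^m+o(1)$ and $\Sigma=P_y(1,c)t^{a-m}+o(1)$. The exponents $a-1$ and $a-m$ are positive and distinct, which gives the curvature condition. With $\Gamma(t)=(t,ct^m)$ we have
\[A=\Gamma'\cdot D^2P(\Gamma)\Gamma'+o(1).\]
The symmetric matrix $D^2P(\Gamma)$ has rank at most one, and $D^2P(\Gamma)\Gamma'=(\nabla P(\Gamma))'\ne0$. So $|A|\gtrsim1$.

In a cylindrical horn $\psi=o(1)$. For $m>0$ this holds because $b>a-m$ gives $\tau=o(w/r^m)$, and for $m=0$ it holds because $\gamma=o(1)$. Hence $A=a(a-1)P(1,c)t^{a-2}+o(1)$. If $k'>h'$, then $\kappa\ge1$. Suppose $k'=h'$, and fix a small $c_0>0$. If $h_2<c_0h'$, then $\Sigma=c_1t^b+O(c_0)+o(1)$ with $c_1\ne0$, and $(2.2)$ gives the curvature condition. If $h_2\ge c_0h'$, then $\max|F_{vv}|\gtrsim c_0$ and $\mathcal H=AF_{vv}+o(1)$, so $\kappa\gtrsim1$.

Lemma 4.2 therefore applies. Interpolating its bounds with each other and with the trivial $L^\infty$ bound gives
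\[\|\mu_\chi\|_{p,\lambda}\lessapprox\begin{cases}rw(\lambda h)^{-1/p}(\lambda k')^{-1/p},&p\ge4,\\ rw(\lambda h)^{-1/p}(\lambda k')^{-(1/2-1/p)}(\lambda k'')^{-(2/p-1/2)},&2\le p\le4.\end{cases}\]
Each of $\lambda h$, $\lambda k'$, $\lambda k''$ is at least $1$, and the decay exponents add up to $2/p>s$. Reduce these exponents, starting from the right, until they add up to $s$. The resulting expression is at most $\lambda^{-s}$: by $(2.1)$ if $s\le1/p$, by $(3.6)$ if $1/p<s\le1/2$, and by $(3.7)$ if $s>1/2$.

\subsection{Bounds for singular horns}

In this section we assume $(n+1)s\le2$. By $(3.9)$ this always holds if $n\ge3$. The part of the horn with $x\sim r$ has mass $O(1/\lambda)$ if $\rho r^m<1/\lambda$. Otherwise apply Lemma 3.2 with $\bar w=1/\lambda$, and discard the pieces with $w=\bar w$, which have mass $O(1/\lambda)$. In the notation of Lemma 3.4, we show that the other pieces satisfy
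\[\|\mu_\chi\|_{2,\lambda}\lessapprox\begin{cases}rw\,(\lambda\Delta^{1/2})^{-1},&\lambda h_2\ge R,\\ rw\,(\lambda h_\sharp)^{-1},&\lambda h_2<R.\end{cases} \tag{4.11}\]
Lemma 3.4 and the interpolation in $(4.2)$ then give $(4.1)$.

Write $\Phi=S-\omega x-\sigma y$ as a function of $(t,v)$. The part that depends on $v$ is $h_2(F(t,v)-\zeta(t)v)$, where $h_2F$ consists of the terms of $\tilde S$ of degree at least $2$ in $u$, and
\[\zeta(t)=w\big(\sigma-S_y(rt,\gamma(rt))\big)/h_2.\]
Here $F$ is bounded in $C^\infty$, and $\zeta$ is monotone with $|\zeta'|\sim h_1/h_2$.

Suppose $\lambda h_2\ge R$. Localize $\chi$ to a square of small fixed size. By Lemma 3.2 and $(3.1)$, $|F_{vv}|\sim1$ and $|H|\sim\tilde H^*$ on a neighborhood of the square. Apply stationary phase in $v$, treating $t$ and $\zeta$ as independent parameters. Up to a negligible error this gives
\[\hat\mu_\chi(\xi)=rw(\lambda h_2)^{-1/2}\int e^{-i\xi_3\Phi(t,v^*(t))}\mathfrak a(t,\zeta(t))\,dt,\]
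where $\mathfrak a$ is bounded in $C^1$ and supported in a small rectangle on which the critical point $v^*$ is defined. Since $\zeta$ is monotone, $\mathfrak a(t,\zeta(t))$ has bounded variation and is supported in a single interval on which $v^*(t)$ is defined. At $v^*$ we have $S_y=\sigma$, so by $(3.4)$
\[\frac{d^2}{dt^2}\Phi(t,v^*(t))=\frac{\Phi_{tt}\Phi_{vv}-\Phi_{tv}^2}{\Phi_{vv}}=\frac{r^2w^2H}{\Phi_{vv}}.\]
This has size $\Delta/h_2$, and van der Corput's lemma gives the first bound in $(4.11)$.

Suppose $\lambda h_2<R$. Integrating by parts, the $v$ integral is $O((1+\lambda h_2|\zeta(t)|/R)^{-2})$. So the double integral is $O(\min(1,R/(\lambda h_1)))$, which is $\lessapprox(\lambda h')^{-1}$. This suffices if $h\le Ch'$. Otherwise $h=h_0$, and for fixed $v$
\[\Phi+\omega rt=h\big(c_1t^\alpha+O(1/C)+o(1)\big)-\sigma r^m\big(ct^m+o(1)\big)\]
in $C^4$, where $c_1\neq0$ and $\alpha>a>m>1$. For $C$ large, $|\Phi_{tt}|+|\Phi_{ttt}|\sim h+|\sigma|r^m$, and this quantity also bounds $\Phi_{tttt}$. By van der Corput's lemma the integral is then also $\lesssim(\lambda h)^{-1/3}\lessapprox(\lambda h)^{-1/3}(\lambda h_2)^{-2/3}$. This proves the second bound in $(4.11)$. It did not use the lower bounds of Lemma 3.2.

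\subsection{The remaining singular horn}

We are left with $n=2$ and $s>2/3$. By $(2.1)$ and the bounds on $a$ preceding $(3.9)$, this forces $m=2$, $a=4$ and $P=c_1(y-cx^2)^2$. Let $\gamma$ be the analytic solution of $S_y(x,\gamma(x))=0$. In its chart $h_1=0$, and $S^\flat$ is $u^2$ times a unit. If $g$ vanishes to order $\alpha$, then $\alpha\ge5$ and $\eta\le1/2+1/\alpha$. So $\alpha=5$ and $s<7/10$.

By $(3.4)$, $\tilde H$ is $x^3$ times a unit plus $u$ times a unit. Decompose as in Lemma 3.2, using only this arc and $\bar w=C_0r^3$ with $C_0$ large. On the pieces with $w>\bar w$ we have $|H|\sim\tilde H^*$ and $|S_{yy}|\sim1$. Since $h_1=0$, Lemma 3.4 and $(4.11)$ handle these pieces. They also handle the piece with $w=\bar w$ if $\lambda h_2<R$.

For the last piece, let $h=r^5$, $h_2=\bar w^2$, $\Lambda=\lambda h$ and $\Lambda'=\lambda h_2\in[R,\Lambda]$. Rescale as in $(4.10)$, with $k'=h_2$. As $r\to0$ we have $\tau\to0$, $F\to c_1v^2$, $z\to c_2t^5$ and $\psi\to c_3t^2$, where $c_1c_2c_3\ne0$. We will show that
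\[\|\nu\|_{8/3,\Lambda}\lessapprox\Lambda^{-1/4}(\Lambda')^{-1/2}=(\lambda h_\sharp)^{-3/4}. \tag{4.12}\]
By duality and interpolation this gives $\|\mu_\chi\|_{p,\lambda}\lessapprox rw(\lambda h_\sharp)^{-\min(2/p,3/4)}$. Since $s<3/4$, Lemma 3.4 then gives $(4.1)$.

The multiplier is negligible unless $\sigma$ lies in a bounded interval on which the critical point $v^*(t,\sigma)$ in $v$ exists. There stationary phase gives
\[\hat\nu(\xi)=(\Lambda')^{-1/2}\int e^{-i\xi_3(\Theta(t,\sigma)-\omega t)}\mathfrak a(t,\xi)\,dt,\qquad\Theta=c_2t^5-c_3\sigma t^2+o(1),\]
with $\mathfrak a$ uniformly smooth in $t$. Localize $\sigma$ smoothly to intervals of small fixed length. If $|\Theta_{tt}|\gtrsim1$ on the support, the multiplier is $O((\Lambda\Lambda')^{-1/2})$. Its $L^{8/3}$ norm is then $O((\Lambda\Lambda')^{-3/8})$, which suffices as $\Lambda'\le\Lambda$.

Otherwise $\Theta_{tt}$ has a simple zero $t(\sigma)$ inside $[\frac14,4]$, with $t(\sigma)^3=c_3\sigma/(10c_2)+o(1)$. Put
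\[G(\sigma)=\Theta_t(t(\sigma),\sigma)=-15c_2t(\sigma)^4+o(1).\]
Then $|G''|\sim1$ and $|\Theta_t-G(\sigma)|\sim|t-t(\sigma)|^2$. The region $|\omega-G(\sigma)|\gtrsim1$ is treated as in the preceding paragraph. Split the rest smoothly into regions $|\omega-G(\sigma)|\sim L^2$, with $L$ dyadic and $(R/\Lambda)^{1/3}\le L\lesssim1$. For the least $L$, take $|\omega-G(\sigma)|\lesssim L^2$ instead. Call the resulting operators $T_L$. By van der Corput's lemma,
\[\|T_L\|_{2\to2}\lessapprox M_L:=(\Lambda\Lambda'L)^{-1/2}.\]

Split $T_L$ further according to intervals $I$ of length $L$ in $\sigma$, with centers $\sigma_I$. Since $\Lambda L^3\ge R$, integration by parts in $t$ lets us restrict $\chi$ to $|t-t(\sigma_I)|\lesssim L$, with negligible error. Integration by parts in $v$ then lets us restrict it to $|v-v^*(t,\sigma_I)|\lesssim L+(R/\Lambda')^{1/2}$. The resulting kernel has $L^1$ norm $\lessapprox L(L+(\Lambda')^{-1/2})$. Interpolate to $L^4$, and apply $(4.4)$ and $(4.5)$ with $\kappa=L^2$ and the roles of $\omega$ and $\sigma$ exchanged. This gives
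\[\|T_L\|_{4\to4}\lessapprox L^{-1/4}\big(M_LL(L+(\Lambda')^{-1/2})\big)^{1/2}.\]
Taking the geometric mean with the $L^2$ bound, and using $L\ge\Lambda^{-1/3}$,
\[\|T_L\|_{8/3\to8/3}\lessapprox(\Lambda\Lambda')^{-3/8}\big(1+L^{-1}(\Lambda')^{-1/2}\big)^{1/4}\lesssim(\Lambda\Lambda')^{-3/8}+\Lambda^{-7/24}(\Lambda')^{-1/2}.\]
Both terms are at most $\Lambda^{-1/4}(\Lambda')^{-1/2}$. Summing in $L$ proves $(4.12)$, and the proof of $(4.1)$ is complete.

\subsection{Sharpness}

Let $p\ge2$ and $q=p'$, and let $\phi\ge0$ satisfy $\phi\gtrsim1$ on a neighborhood $V_0$ of the origin. Suppose that $T$ maps $L^q$ to $L^q_s$ for some $0<s<1$. We show that $s\le\fs(p)$. By duality, and since $0<\fs(p)<1$, this proves part 2 of Theorem 1.1.

The assumption gives $\|\mu\|_{q,\lambda}\lesssim\lambda^{-s}$. Let $Z\subset\R^2$ be a rectangle centered at the origin, and let $0<\delta<1$. Choose a Schwartz function $\varphi\ge1_{[-1,1]}$ with $\hat\varphi$ compactly supported, and put $f(x',x_3)=1_Z(x')\varphi(x_3/\delta)$. The part of $f$ with $|\xi_3|\sim\lambda$ vanishes unless $\lambda\lesssim1/\delta$, and it has $L^q$ norm $O(|Z|^{1/q}\delta\lambda^{1-1/q})$. The part with $|\xi_3|\lesssim1$ satisfies the same bound with $\lambda=1$. Bernstein's inequality in $x_3$ gives
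\[\Big\|\sup_{x_3}Tf\Big\|_{L^q(\R^2)}\lesssim\sum_{1\le\lambda\lesssim1/\delta}|Z|^{1/q}\delta\lambda^{1-s}\lesssim\delta^s|Z|^{1/q},\]
the sum being dyadic. By positivity,
\[\Big\|\sup_{x_3}\big|\{(x,y)\in V_0\cap(x'+Z):|S(x,y)-x_3|\le\delta\}\big|\Big\|_{L^q(dx')}\lesssim\delta^s|Z|^{1/q}. \tag{4.13}\]
Taking $Z=[-\delta,\delta]^2$ gives $s\le2/p$. Taking $Z=[-1,1]^2$ gives $s\le\eta$.

Now fix a chart and $B>0$. For small $r$ put $w=r^B$, $h=r^{e(B)}$, $h'=r^{e^\flat(B)}$ and $l=rh'/(4h)$. If $S^\flat\equiv0$, replace $e^\flat(B)$ by an arbitrarily large number. For $x_1\in[r,2r]$, $(3.1)$ gives
\[|S(x,y)-g(x_1)|\le Ch'\qquad\text{when }|x-x_1|\le l,\ \ |y-\gamma(x)|\le w.\]
So $(4.13)$ with $Z=[-l,l]\times[-1,1]$ and $\delta=Ch'$ gives $lw\,r^{1/q}\lesssim(h')^sl^{1/q}$. Equivalently, $rw\lesssim h^{1/p}(h')^{s-1/p}$. Letting $r\to0$, we get
\[1+B\ge e(B)/p+(s-1/p)e^\flat(B).\]
Hence $s\le\fs(p)$.

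We proved boundedness using only the restricted infimum of Theorem 2.1, and we have just shown that the conditions from all charts are necessary. So the two versions of $(1.4)$ agree. This completes the proofs of Theorems 1.1 and 2.1. \qed

\subsection{The proof of Theorem 1.2}

The multiplier $\hat\mu(\xi)\chi_1(\xi_3/\lambda)$ has a kernel bounded by $C\lambda$, so it maps $L^1$ to $L^\infty$ with norm $O(\lambda)$. Given $(X,Y)\in\mathcal P$, its norm on $L^{1/X}$ is $O(\lambda^{-s})$ for some $s>Y$. Interpolate, with weight $Y/(1+Y)$ on the first bound. At the image of $(X,Y)$ this gives the norm $O(\lambda^{(Y-s)/(1+Y)})$, which is summable over dyadic $\lambda\ge1$. The part with $|\xi_3|\lesssim1$ has a bounded integrable kernel. This proves the first assertion.

For the second, suppose that $T$ maps $L^p$ to $L^q$. Translation invariance forces $p\le q$, so $(1/p,1/q)$ is the image of some $(X,Y)$ with $0<X<1$ and $Y\ge0$. By duality we may assume $X=1-1/p_0$ with $p_0\ge2$.

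Suppose that $V_0$ contains $N$ disjoint translates of a rectangle $Z$, on each of which $S$ varies by $O(\delta)$. If $f$ is the indicator of $2Z\times[-C\delta,C\delta]$, then $Tf\gtrsim|Z|$ on a set of measure $\gtrsim N|Z|\delta$. Hence
\[|Z|\,N^X\lesssim\delta^Y.\]
Squares of side $\delta$, with $N\sim\delta^{-2}$, give $Y\le2/p_0$. The single rectangles $[0,r]\times[0,r^B]$ give $Y\le\inf_B(1+B)/\ord_BS=1/d(S)=\eta$.

Finally, take a chart of a cylindrical horn and $B>m$, with $w,h,h',l$ as in Section 4.6. Since $h'\le hw/r^m$, we have $l|\gamma'|\lesssim w$ for $x\sim r$. So $S$ varies by $O(h')$ on each of $N\sim h/h'$ disjoint $l\times w$ rectangles centered on the arc. This gives $(3.5)$ with $(p_0,Y)$ in place of $(p,s)$. By Theorem 2.1, $Y\le\fs(p_0)$, so $(1/p,1/q)$ lies in the closure of $\mathcal P'$. \qed

\section{References}

\parindent=0pt \parskip=4pt

[AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, {\it Singularities of differentiable maps}, Volume II, Birkh\"auser, 1988.

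[BDIM] S. Buschenhenke, S. Dendrinos, I. A. Ikromov, D. M\"uller, {\it $L^p$-estimates for FIO-cone multipliers}, arXiv:2511.05243.

[GGM] S. Gan, L. Guth, D. Maldague, {\it An exceptional set estimate for restricted projections to lines in $\R^3$}, arXiv:2209.15152.

[G1] M. Greenblatt, {\it Smooth and singular maximal averages over 2D hypersurfaces and associated Radon transforms}, Adv. Math. {\bf 377} (2021), Paper No. 107465.

[G2] M. Greenblatt, {\it Hessian determinants and averaging operators over surfaces in $\R^3$}, arXiv preprint, December 2021.

[G3] M. Greenblatt, {\it Fourier decay and $L^p$ Sobolev smoothing for weighted hypersurface measures in $\R^3$}, arXiv:2606.30446.

[GWZ] L. Guth, H. Wang, R. Zhang, {\it A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. {\bf 192} (2020), 551--581.

[HHY] Y. Heo, S. Hong, C. W. Yang, {\it Sobolev estimates for averaging operators over a convex hypersurface in $\R^3$}, J. Math. Anal. Appl. {\bf 412} (2014), 244--268.

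[IKM] I. A. Ikromov, M. Kempe, D. M\"uller, {\it Estimates for maximal functions associated with hypersurfaces in $\R^3$ and related problems of harmonic analysis}, Acta Math. {\bf 204} (2010), 151--271.

[ISS] A. Iosevich, E. Sawyer, A. Seeger, {\it On averaging operators associated with convex hypersurfaces of finite type}, J. Anal. Math. {\bf 79} (1999), 159--187.

[M] D. Maldague, {\it A sharp square function estimate for the moment curve in $\R^3$}, arXiv:2210.17436.

[PhS] D. H. Phong, E. M. Stein, {\it The Newton polyhedron and oscillatory integral operators}, Acta Math. {\bf 179} (1997), 105--152.

[PrS] M. Pramanik, A. Seeger, {\it $L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. {\bf 129} (2007), 61--103.

[Sch] J. Schwend, {\it Near optimal $L^p\to L^q$ estimates for Euclidean averages over prototypical hypersurfaces in $\R^3$}, arXiv:2012.15789.

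[St] E. M. Stein, {\it Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\end{document}
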